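\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\dRic}{\mathring{\mathrm{Ric}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tR}{\widetilde R}
\newcommand{\hR}{\widehat R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cK}{\mathcal K}

\title[Critical metrics on all closed orientable three-manifolds]{Critical metrics for quadratic curvature functionals\\ on all closed orientable three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed orientable three-manifold carries smooth critical metrics of the volume-constrained functional $\mathfrak F^2_t=\int|\Ric|^2dV+t\int R^2dV$, for arbitrarily large values of $t$. The metrics are close to the hyperbolic metric of a knot complement, whose cusp is filled by a thin, almost scalar-flat solid torus of Kasner type. The filling slope is allowed to be short, which is why there is no topological restriction. The proof is variational, and $t$ arises as a Lagrange multiplier.
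\end{abstract}

\maketitle

\centerline{\bf AMS subject classification: 53C21, 53C25, 57K32, 58E11}

\section{Introduction}

Berger \cite{Ber} proposed to look for distinguished Riemannian metrics among the critical points of functionals that are quadratic in the curvature; see also \cite[Chapter 4]{Bes}. In dimension three these functionals are the multiples of
$$
\mathfrak F^2_t=\int|\Ric|^2\,dV+t\int R^2\,dV\quad(t\in\mathbb R)\qquad\text{and}\qquad \mathfrak S^2=\int R^2\,dV .
$$
The integrand of $\mathfrak F_t^2$ is positive definite exactly when $t>-\frac13$. On a closed manifold, \emph{critical} will mean critical among the metrics of the same volume.

Much of the theory concerns rigidity. Extending work of Anderson \cite{An2}, Catino, Mastrolia and Monticelli \cite{CMM1} showed that, for $t>-\frac13$, a complete three-manifold which is critical under all compactly supported variations is flat. The analogous questions for $\mathfrak S^2$ are treated in \cite{CMM1,CMM2,Zh,CMM3}, and the endpoint $t=-\frac13$ in \cite{An2,BD}.

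Less is known about existence. Metrics of constant curvature are critical, and there are further locally homogeneous examples \cite{La,GV1,BCG}. Anderson \cite{An1,An3} minimized quadratic functionals on arbitrary closed three-manifolds, with a view to geometrization. Minimizing sequences may collapse, however, and one obtains a critical metric only on an open subset, which can be empty. We know of no previous critical metric of any $\mathfrak F_t^2$ on a closed three-manifold that does not admit one of Thurston's geometries.

We show that, once $t$ is allowed to vary, there is no topological obstruction at all.

\begin{teo}\label{t-main}
Let $M$ be a closed, connected, orientable three-manifold. There are constants $T_0,C>1$ such that, for every $T\ge T_0$, $M$ carries a smooth non-Einstein critical metric of $\mathfrak F^2_t$ for some $t\in[T,CT]$.
\end{teo}

\begin{rem}
The proof gives more. There is a hyperbolic knot in $M$, whose complement $N$ has volume $\cV$, such that the suitably scaled critical metrics satisfy
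$$
\int_M|\dRic|^2\,dV\approx t^{-1/15},\qquad 48\,\cV-\int_M(R^2+12)\,dV\approx t^{-16/15},
$$
where $\dRic$ is the traceless Ricci tensor. As $t\to\infty$ they converge to the complete hyperbolic metric of $N$, locally in $H^2$ and up to diffeomorphisms. We do not prove existence for every large $t$, nor for prescribed values such as $t=0$.
\end{rem}

The idea is the following. The manifold $M$ is a Dehn filling of $N$, in general along a short slope, so the cusp cannot be closed with negative curvature. But along the scalar-flat Kasner metric
$$
dr^2+r^{-6/13}d\phi^2+r^{24/13}d\psi^2
$$
the meridian, parametrized by $\phi$, becomes longer as $r$ decreases. It eventually reaches the curvature scale and can then be filled. Such a filling lowers $\int(R^2+12)$ below its hyperbolic value by an amount $G$ of order $z^{16}$, at a cost $Z=\int|\dRic|^2$ of order $z$. We maximize $G/(Z+z)^{17}$ in a class of metrics that are almost torus-invariant near the knot. Most of the work goes into showing that the maximum lies in the interior of this class. For this we use Perelman's computation of the Yamabe invariant, two one-dimensional identities, and a knot whose cusp shape is not a fraction with small denominator. The last property keeps the solid torus thin all the way to its core. No nondegeneracy of a model solution is needed.

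Some of the ideas come from earlier work. The functional $\mathfrak S^2+\eps Z$ and its $H^2$ theory are due to Anderson \cite{An1,An3}. Gursky and Viaclovsky \cite{GV2} used the freedom in $t$ to remove a gluing obstruction in dimension four. Averaging over the cusp torus is a basic tool in the Einstein Dehn fillings of Anderson \cite{An4} and Bamler \cite{Ba}, where the slopes are long.

Section \ref{s2} contains the Euler--Lagrange equation and the choice of the knot. In Sections \ref{s3} and \ref{s4} we study invariant and almost invariant metrics on a solid torus. Section \ref{s5} contains the a priori estimates and Section \ref{s6} the choice of gauge. Theorem \ref{t-main} is proved in Section \ref{s7}.

\section{Euler--Lagrange equation and preliminaries}\label{s2}

\subsection{The functionals}
We work with metrics of Sobolev class $H^2\subset C^{1/2}$ and with diffeomorphisms of class $H^3$. The functionals
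$$
J(g)=\int(R^2+12)\,dV,\qquad Z(g)=\int|\dRic|^2\,dV
$$
are smooth and weakly lower semicontinuous on such metrics. For $\eps>0$,
\begin{equation}\label{e-t}
J+\eps Z=\eps\,\mathfrak F_t^2+12\,\mathrm{Vol},\qquad t=\tfrac1\eps-\tfrac13 .
\end{equation}
So a stationary point of $J+\eps Z$ is a critical metric of $\mathfrak F_t^2$. It is smooth in harmonic coordinates: see \cite[Theorem 4.1]{An1} for $t=-\frac14$, and \cite[Lemma 4.1]{CMM1} for other $t\neq-\frac38$. Indeed, the Euler--Lagrange equation has the form
$$
\Delta\Ric=(1+2t)\nabla^2R+\Ric*\Ric+\mathrm{const}\cdot g,\qquad (3+8t)\Delta R=\Ric*\Ric+\mathrm{const}.
$$
This gives first $R\in L^p$ and then $\Ric\in L^p$ for all $p<3$, and one bootstraps.

We use the following theorem of Perelman \cite{Pe}; see \cite[Section 93]{KL} and \cite{An5}. If the hyperbolic pieces of a closed, orientable, irreducible three-manifold have total volume $\cV'>0$, then every conformal class on it has Yamabe constant at most $-6\cV'^{2/3}$. Rescaling a test function, we get
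\begin{equation}\label{e-per}
\inf_f\cY_g(f)\le-4\cV',\qquad\text{where}\quad \cY_g(f)=\int\big(8|\nabla f|^2+Rf^2+2f^6\big)dV .
\end{equation}
By approximation this also holds for $H^2$ metrics.

\subsection{The knot}
The \emph{shape} $x_0+iy_0$ of a hyperbolic knot, with $y_0>0$, is the ratio of the translations given by a longitude and by the meridian on a cusp torus. Its real part is defined modulo $1$. Let $F_q$ be the set of fractions with denominator at most $q$.

\begin{lemma}\label{l-knot}
There is $y_*>1$ such that, for every $q$, $M$ contains a hyperbolic knot with $y_*^{-1}\le y_0\le y_*$ and $x_0\notin F_q$.
\end{lemma}

\begin{proof}
Let $B\subset M$ bound a disc, and remove a ball neighbourhood of this disc. By \cite[Theorem 1.1]{My}, what is left contains two arcs joining the two sides of the disc, whose exterior is irreducible, boundary-irreducible, atoroidal and anannular. We arrange that they close up to a knot $\cK_0$. By the gluing lemma \cite[Lemma 2.1]{My} and Thurston's hyperbolization theorem, $\cK_0\cup B$ is a hyperbolic link.

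Draw the Borromean rings as a component $\cK_1$ and two circles $B_1,B_2$ bounding disjoint discs, each crossed twice by $\cK_1$ in opposite directions. For cone angles $\alpha_j<\pi$ on the three components, their lengths $l_j$ satisfy \cite{Me}
$$
\tanh\tfrac{l_j}4=S^{-1}\tan\tfrac{\alpha_j}2,\qquad S^4-\Big(1+\sum\tan^2\tfrac{\alpha_j}2\Big)S^2-\prod\tan^2\tfrac{\alpha_j}2=0 .
$$
Let the angles at $\cK_1$ and $B_1$ tend to zero and continue analytically \cite{NZ}. We find that $\cK_1$ has shape $2i\cosh(\eta/2)$, where $\eta$ is the logarithmic holonomy of the meridian of $B_2$. The cusp of $B_2$ has shape $2i$, so its $1/n$ filling has $\eta=2\pi i/(1+2in)+O(n^{-3})$. For large $n$ this filling is a hyperbolic link in $S^3$, in which $\cK_1$ has a shape tending to $2i$, with real part $\pm\pi^2/(4n^3)+O(n^{-4})$.

The twice-punctured discs bounded by $B$ and $B_1$ are totally geodesic, and one may cut the two link complements along them and glue them to each other isometrically \cite{Ad}. The result is the complement of a link $\cK'\cup B'$ in $M$, where $B'$ bounds a disc. Here $\cK'$ is connected, because the arcs of $\cK_0$ join opposite sides of the disc while those of $\cK_1$ return to the same side. The cusp torus of $\cK'$ is made of the flat annuli into which the cusp tori of $\cK_0$ and $\cK_1$ have been cut. The seams of the punctured discs mark two antipodal points on each boundary circle, and the gluing matches these points. So the shapes add, modulo $\frac12\mathbb Z$.

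Hence, for large $n$, the real part of the shape of $\cK'$ is not in $F_q$, while the imaginary part converges. Finally, $1/m$ filling on $B'$ changes neither $M$ nor the meridian of $\cK'$. For large $m$ it gives a hyperbolic knot of almost the same shape.
\end{proof}

\subsection{Notation}
Let $(N,g_0)$ be the hyperbolic complement of a knot given by Lemma \ref{l-knot}, and let $\cV$ be its volume. Choose $\delta>0$ with
$$
4\delta<\operatorname{dist}(x_0,F_q),\qquad x_0\pm\delta\notin\mathbb Q .
$$
Let $V\subset M$ be the solid torus bounded by the cusp torus of area $A_T$. We fix an action of $T^2$ on $V$ that agrees with the isometric action on the cusp down to depth $10$. Let $N_0\subset N$ be the compact part that ends at depth $2$ in $V$. For small $z>0$ put
$$
G(g)=48\,\cV-J(g),\qquad \cO(g)=\frac{G(g)}{(Z(g)+z)^{17}} .
$$

The letter $\delta_0$ denotes a small absolute constant. Constants $c,C$ depend only on $y_*$, constants $C_K$ depend also on a number $K$, and $\approx$ means equality up to a factor $C$. The parameters are chosen in the order
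$$
K,\qquad q,\qquad \text{the knot and }\delta,\qquad A_T,\qquad\delta_1,\qquad z .
$$
We take $K,q$ large and $A_T,\delta_1,z$ small, each as much as the previous choices require. The symbol $o(1)$ refers to $z\to0$.

\section{Invariant metrics}\label{s3}

After an equivariant change of coordinates, an invariant metric on $V$ has the form
$$
\bar g=dr^2+a^2\big[(d\phi+x\,d\psi)^2+y^2d\psi^2\big],\qquad 0<r\le L,\quad \phi,\psi\in\mathbb R/\mathbb Z .
$$
Here $a(r)$ is the length of the meridian, $x+iy$ is the shape of the torus at distance $r$ from the core, and $A=a^2y$ is its area. Define $u$ and $\sigma=\sigma_1+i\sigma_2$ by
$$
A'=2uA,\qquad y'=-2\sigma_1y,\qquad x'=2\sigma_2y ,
$$
so that $a'=(u+\sigma_1)a$. The shape operator of the tori has eigenvalues $u\pm|\sigma|$, and the Gauss and Riccati equations give
\begin{equation}\label{e-curv}
R=-4u'-6u^2-2|\sigma|^2,\qquad |\dRic|^2=2|\sigma'+2i\sigma_2\sigma+2u\sigma|^2+\tfrac23\big(u'+2|\sigma|^2\big)^2 .
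\end{equation}
In particular $|\sigma|^2\le u^2+C|\Ric|$. The cusp corresponds to $u=1$, $\sigma=0$. We write $v=u-1$.

At the core, $au\to\pi$, $\sigma/u\to1$ and $uA\to A'(0)/2>0$. Conversely, these conditions and $\int|\Ric|^2<\infty$ give an $H^2$ metric. More precisely, let $E=\int_{r\le D}|\Ric|^2dV$, and let $e_0$ be the flat invariant metric with the same core length and with $x\equiv x(D)$. The Jacobi equation and Hardy's inequality show that, if $ED^2/A'(0)$ is small, then
\begin{equation}\label{e-core}
|\bar g-e_0|^2\le C\frac{ED^2}{A'(0)}\quad\text{on }\{r\le D\},\qquad \int_{r\le D}|\nabla^2(\bar g-e_0)|^2\le CE .
\end{equation}

\subsection{Two identities}
By \eqref{e-curv}, for any function $w(u)$,
\begin{equation}\label{e-cal}
(R^2+12)A-(Aw)'=A\Big[\big(R+\tfrac18w_u\big)^2+H_w+\tfrac12w_u|\sigma|^2\Big],
\end{equation}
where $H_w=12-2uw+\frac32u^2w_u-\frac1{64}w_u^2$. We use the choices
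\begin{align*}
w&=12u(u^2+1), & H_w&=\tfrac{39}4(u^2-1)^2,\\
w_\beta&=24+48v+\beta v^2, & H_{w_\beta}&=\big(4\beta-\tfrac{\beta^2}{16}-24\big)v^2+O(v^3).
\end{align*}
The coefficient of $v^2$ is $\frac{39}4$ for $\beta=54$ and $-\frac94$ for $\beta=58$. Note that $w=w_\beta+O(v^2)$.

When $u>0$ we use the variable $d\tau=u\,dr$, denote $\tau$-derivatives by a dot, and set
$$
s=s_1+is_2=\sigma/u,\qquad \hR=R/u^2,\qquad Y=Au^3 .
$$
Then $(\log A)^{\cdot}=2$, $\dot y=-2s_1y$, $\dot x=2s_2y$, and
\begin{equation}\label{e-tau}
(\log au)^\cdot=-\tfrac12|s-1|^2-\tfrac14\hR,\qquad (\log Y)^\cdot=-\tfrac12(5+3|s|^2)-\tfrac34\hR .
\end{equation}
Completing a square gives the second identity,
\begin{equation}\label{e-xi}
\big(\tfrac8{15}\log Y-\log au\big)^\cdot=-\tfrac1{30}|3s+5|^2-\tfrac3{20}\hR .
\end{equation}
The Kasner metric of the Introduction is $s=-\frac53$, $\hR=0$. The functions $s(\tau)$ and $\hR(\tau)$ determine the metric from its values at one radius, and
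\begin{equation}\label{e-Z}
\begin{aligned}
(R^2+12)A\,dr&=\big(Y\hR^2+12A/u\big)d\tau,\\
|\dRic|^2A\,dr&=Y\Big[2\big|\dot s+2is_2s+\tfrac12s(1-|s|^2)-\tfrac14\hR s\big|^2+\tfrac16\big(3|s|^2-3-\tfrac12\hR\big)^2\Big]d\tau .
\end{aligned}
\end{equation}

\subsection{Tame metrics}
Let $\omega=(z+A^{3/4})^{-1}$. We call $\bar g$ \emph{$K$-tame} if $u>0$, $y(L)\approx1$, and there are radii $r_c<r_0$ such that:
\begin{enumerate}
\item[(T1)] $Y(r_c)/z$ and $A(r_0)/z^{16}$ lie in $[K^{-1},K]$;
\item[(T2)] $|v|\le\delta_0$ on $[r_0,L]$;
\item[(T3)] $\int_0^{r_c}|s-1|^2d\tau+\int_{r_c}^{r_0}|3s+5|^2d\tau+\int_0^{r_0}|\hR|\,d\tau+\int_{r_0}^L(|\sigma|+|\sigma|^2)\,dr\le K$;
\item[(T4)] $\int_V\omega|\Ric|^2dV\le K$.
\end{enumerate}
Limits of integration are always given as radii. We call $\bar g$ \emph{strictly tame} if these conditions hold with $K=C$ and with $\delta_0/2$ in place of $\delta_0$. The intervals $(0,r_c]$, $[r_c,r_0]$ and $[r_0,L]$ are the \emph{core}, the \emph{neck} and the \emph{cusp}.

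\begin{lemma}\label{l-tame}
Let $\bar g$ be $K$-tame.
\begin{enumerate}
\item[(i)] We have $u\ge1/C_K$, and $u$ varies at most by a factor $C_K$ on unit $\tau$-intervals. On $(0,r_0]$, $Y(\tau')\le C_Ke^{-2(\tau'-\tau)}Y(\tau)$ for $\tau\le\tau'$.
\item[(ii)] On the core, $ru$, $a/r$ and $uA/(zr_c^2)$ lie in $[1/C_K,C_K]$.
\item[(iii)] On the neck, $au\le C_K(Y/z)^{8/15}$, $y\le C_K$ and $|x-x(r_c)|\le C_Ky$. For fixed $0\le k\le3$, the torus of area $z^{16+k}/K$ lies in the neck, and on it $Y=z^{16-10k/3+o(1)}$ and $y=z^{5k/3+o(1)}$.
\item[(iv)] Where $A\le z^2$, we have $|s|^2\le C_K(1+z/Y)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) follows from \eqref{e-tau}, (T2) and (T3). For (ii), note that $(\log uA)^\cdot=\frac12(1-|s|^2)-\frac14\hR$. This is integrable on the core, by the Cauchy--Schwarz inequality, (T4) and (i). Also $au$ is bounded above and below there, by \eqref{e-tau}.

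On a $\tau$-interval of length $T$ in the neck, (T3) shows that $\log Y$ and $\log y$ change by $-\frac{20}3T$ and $\frac{10}3T$, up to errors $C_K(1+\sqrt T)$. Together with \eqref{e-xi} and $\dot x=2s_2y$, this gives (iii).

On a unit $\tau$-interval, $\int|\sigma|^2dr\le C_Ku$. By \eqref{e-curv} and (T4), also $\int(|\sigma|')^2dr\le C_K(z/A+u^3)$. Interpolating between these bounds gives (iv).
\end{proof}

For a tame metric, let $x(\bar g)$ be the value of $x$ on the torus of area $z^{18}$.

\begin{lemma}\label{l-test}
There is a metric on $M$ that equals $g_0$ outside $V$, is invariant and strictly tame on $V$, and satisfies $x(\bar g)=x_0$ and $\cO\ge2c_0/z$. The constant $c_0>0$ depends only on $y_*$.
\end{lemma}

\begin{proof}
We go inwards, keeping $\sigma$ real. Put $A_0=z^{16}$, and let $\Lambda$ be a large absolute constant. For $A_0/100\le A\le\Lambda A_0$ use the hyperbolic metric $\sigma=-A_0/A$, $u^2=1+\sigma^2$. On this piece $(Au)'=2A$, so its energy $J$ is the increment of $24Au=24(A^2+A_0^2)^{1/2}$.

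Join this piece to the exact cusp by letting $v$ and $\sigma$ go linearly to zero on a unit interval. By \eqref{e-cal}, the energy of the whole part $A\ge A_0/100$ is at most $48\cV-24A_0+CA_0/\Lambda$.

Continue with $\hR=0$. Move $s$ to $-\frac53$ in unit time, keep it there for a time $T$, move it to $1$ in unit time, and then keep $s=1$. This part has $u\ge100$, so its energy is less than $A_0$. Hence $G\ge A_0$.

At the beginning of this part $au\approx z^8$. By \eqref{e-tau}, the condition $au\to\pi$ holds for a value $T=\frac94\log\frac1z+O(1)$. Then $Y\approx z$ where $s$ reaches $1$, and $Z\approx z$ by \eqref{e-Z}.
\end{proof}

\section{Almost invariant metrics}\label{s4}

For a metric $g$ on $M$, let $\bar g$ be its average over the torus action on $V$, and let $h=g-\bar g$. The quantities $r,A,u,\dots$ refer to $\bar g$, and we write $x(g)=x(\bar g)$. Put
$$
\|h\|^2=\int_V\omega|\nabla^2h|^2\,dV_{\bar g} .
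$$
We call $g$ \emph{$K$-admissible} if $\bar g$ is $K$-tame and
$$
\|g-g_0\|_{H^2(N_0)}\le\delta_1,\qquad \|h\|^2\le K,\qquad |x(g)-x_0|\le2\delta .
$$
We call $g$ \emph{efficient} if $\cO(g)\ge c_0/z$; in this case $G(g)\ge c_0z^{16}$. We take $\delta_1$ so small that, on $[L-1,L]$, we have $|v|+|\sigma|\le A_T$ and the shape is within $A_T$ of $x_0+iy_0$.

Let $g$ be $K$-admissible, and fix a small constant $\kappa$, to be chosen in Section \ref{s6} independently of $K$. Cover $V$ with bounded overlap by \emph{slabs}: a solid torus of radius $D=r_c/C_K$, and shells of width $D$ comparable to $1/(C_Ku)$. We can arrange that on each slab $\bar g$ is $\kappa$-close in $C^0$ to a flat invariant metric. For the solid torus this follows from \eqref{e-core} and Lemma \ref{l-tame}(ii). On the shells we use product metrics and (T3).

Patch these flat metrics into a smooth invariant metric $\hat g$. It has bounded geometry at scale $D$ on local covers, and
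\begin{equation}\label{e-hat}
|\bar g-\hat g|\le C\kappa,\qquad \int_V\omega\Big(|\hat\nabla^2(\bar g-\hat g)|^2+|\hat\nabla(\bar g-\hat g)|^4+|\Rm(\hat g)|^2\Big)\le C_K .
\end{equation}
Indeed, on the shells the integrand is at most $C_K\omega(|\Ric(\bar g)|^2+u^4)$, and the integral of $\omega u^4$ over them is bounded by Lemma \ref{l-tame}(i).

Let $d=C_Kr_c/q$ on the central solid torus. On each shell, let $d$ be the largest diameter of its tori. Put $\Theta=d^2/(\omega uA)$.

\begin{lemma}\label{l-thin}
On each slab, the orbits have diameter at most $Cd$, and tensors $S$ of zero average satisfy $\int|S|^2\le Cd^2\int|\hat\nabla S|^2$ on each orbit. Moreover
\begin{equation}\label{e-theta}
\Theta\le C_K\begin{cases}q^{-2}&\text{on the core},\\ (d/a)^2(Y/z)^{1/15}&\text{on the neck},\\ 1/\omega&\text{on the cusp}.\end{cases}
\end{equation}
On the neck $d/a\le C_K$, and $d/a\le C_K/q$ outside a bounded $\tau$-distance from $r_0$. Thus $\Theta$ and $d/D$ are as small as we wish, in terms of $K$.
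\end{lemma}

\begin{proof}
The Fourier mode $e^{2\pi i(k\phi+j\psi)}$ has frequency $\frac{2\pi}a\big(k,(j-kx)/y\big)$. Suppose that $x$ is at distance at least $\delta$ from $F_q$, and that $y\le\delta/q$. Then every nonzero frequency has length at least $2\pi q/a$, so the torus has diameter at most $Ca/q$. By Lemma \ref{l-tame}, this applies to all shells of the core and the neck, except those within bounded $\tau$-distance of $r_0$. On the latter $d\le C_Ka$ and $Y=O(z^{16})$. On the cusp the shape is bounded, so $d\le C_K\sqrt A$.

On the neck $\Theta\approx(du)^2z/Y$. So \eqref{e-theta} and the smallness of $d/D$ follow from Lemma \ref{l-tame}. On the shells, the Poincar\'e inequality is that of a flat torus, since $d\ll D$.

On the central flat solid torus, consider one Fourier mode $S$. If $|k|>q$, the Lie derivative along the rotation field gives $|k|\,|S|\le Cr|\nabla S|+C|S|$. Otherwise, the derivative along the axis gives $|S|\le Cb\delta^{-1}|\nabla S|$, where $b=o(r_c)$ is the length of the core.
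\end{proof}

Cut the slabs into pieces $\Sigma$ of width $d$, and put
$$
e(\Sigma)=\int_\Sigma|\nabla^2h|^2,\qquad \vartheta^2=\frac{d^4}{\omega|\Sigma|} .
$$
Then $\vartheta^2\le C_K\Theta$, and $\vartheta^2\le C_K\Theta\,du$ on the shells. Lemma \ref{l-thin} and the Sobolev inequality on the flat covers give
\begin{equation}\label{e-sob}
\int_\Sigma\big(d^{-4}|h|^2+d^{-2}|\nabla h|^2\big)\le C_Ke(\Sigma),\quad \sup_\Sigma|h|\le C_K\vartheta,\quad \int_\Sigma|\nabla h|^4\le C_K\vartheta^2e(\Sigma).
\end{equation}
By \eqref{e-hat} and H\"older's inequality, replacing $\hat\nabla$ by $\nabla$ changes these norms only by terms that can be absorbed.

The curvature of $g$ is the sum of three terms: the curvature of $\bar g$, a term linear in $h$, which has zero average, and a remainder $Q$. The remainder satisfies $|Q|\le C(|h||\nabla^2h|+|\nabla h|^2+|\Rm(\bar g)||h|^2)$. So
\begin{equation}\label{e-Q}
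\int_\Sigma|Q|\le C_Kd^2e(\Sigma),\qquad \int_\Sigma|Q|^2\le C_K\vartheta^2e(\Sigma).
\end{equation}
Let $\tR(r)$ be the average of $R(g)$, and let $\rho=\tR-R(\bar g)$. It follows that, for every interval $I$ that is a union of pieces,
\begin{equation}\label{e-rho}
\int_I\frac{|\rho|}u\,dr\le C_K\sup_I\Theta .
\end{equation}
By Jensen's inequality we also have
\begin{equation}\label{e-jen}
\int_{A\le z^2}|\dRic(\bar g)|^2\,dV_{\bar g}\le Z(g)+C_K\big(Z(g)+z\big)\sup_{A\le z^2}\vartheta .
\end{equation}

\section{A priori estimates}\label{s5}

Throughout this section $g$ is $K$-admissible and efficient.

\subsection{The cusp}
On the cusp, both $\Theta$ and $\vartheta$ are at most $C_K(z^{1/2}+A^{1/2})$.

\begin{lemma}\label{l-cut}
For $r_1\in[r_0,L-1]$, with $A_1=A(r_1)$ and $u_1=u(r_1)$,
$$
G(g)\le A_1w_{58}(u_1)-\int_0^{r_1}(1-C_K\vartheta)(\tR^2+12)A\,dr+C_KA_1\big(z^{1/2}+A_1^{1/2}\big).
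$$
\end{lemma}

\begin{proof}
We continue $\bar g$ below $r_1$ by a new invariant metric. First bring $\sigma$ to zero in a very short interval. Then prescribe $R=-\frac18(w_{58})_u$, that is, $v'=\frac58v+O(v^2)$, so that $v\to0$ inwards. When the area has become very small, bring $u$ to zero and stop. By \eqref{e-cal}, this continuation has energy at most $A_1w_{58}(u_1)$, up to an arbitrarily small error which we omit.

Let $g''$ be equal to $g$ for $r\ge r_1$ and to the continuation below, and compute its integrals piecewise. Let $g'$ be obtained from $g''$ by replacing $h$ with $\chi h$ on the layer $r_1\le r\le r_1+1$, where $\chi$ increases from $0$ to $1$. Then $g'$ defines an $H^2$ metric on the double of $N$. By \eqref{e-per}, there is a function $f$ with $\cY_{g'}(f)\le-4\cV$, again up to an arbitrarily small error.

The identity
$$
\tfrac1{12}(R^2+12)+Rf^2+2f^6=\tfrac1{12}(R+6f^2)^2+(f^2-1)^2(2f^2+1)
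$$
gives
\begin{equation}\label{e-P}
\tfrac1{12}J(g'')+\cY_{g''}(f)\ge P:=\int\big(8|\nabla f|^2+(f^2-1)^2(2f^2+1)\big)\,dV_{g''}.
\end{equation}

We now compare $\cY_{g'}$ with $\cY_{g''}$; their integrands differ only on the layer. The terms $|\nabla f|^2$ and $f^6$ change by at most $C_K\vartheta(P+A_1)$. Let $\varrho$ be the difference of the two densities $R\,dV/dV_{\bar g}$. As in \eqref{e-Q}, $\int\varrho^2\le C_K/\omega$, and the average of $\varrho$ has $L^1$ norm at most $C_KA_1/\omega$.

Write $f=\bar f+f^\circ$, where $\bar f$ is the average of $f$. On the layer,
$$
\sup\bar f^2\le C(1+P/A_1),\qquad \|f^\circ\|_{L^2}^2\le C_KA_1P,\qquad \|f^\circ\|^2_{L^4}\le C_KA_1^{1/4}P .
$$
Expanding $f^2$ we obtain $|\int\varrho f^2|\le\frac12P+C_KA_1/\omega$. Hence
$$
\cY_{g''}(f)\le-4\cV+P+C_KA_1\big(z^{1/2}+A_1^{1/2}\big).
$$
With \eqref{e-P}, this bounds from below the energy of $g$ outside $\{r\le r_1\}$. On $\{r\le r_1\}$ we use \eqref{e-sob} and Jensen's inequality.
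\end{proof}

\begin{lemma}\label{l-cusp}
For $r\in[r_0,L-1]$,
\begin{equation}\label{e-cusp}
\int_{r_0}^r\big[(\tR+6)^2+v^2+|\sigma|^2\big]A\,dr\le C_K\big(z^{16}+Az^{1/2}+A^{7/6}\big).
\end{equation}
There is a radius $r_1$, with $z^{15.9}\le A_1\le z^{15.8}$, at which $A(v^2+|\sigma|^2)=o(z^{16})$. On $[r_1,L]$ we have $|v|<\delta_0/4$, and the shape stays within $C_KA_T^{1/12}$ of $x_0+iy_0$.
\end{lemma}

\begin{proof}
Identity \eqref{e-cal} holds with $\tR$ in place of $R$, up to a term $\frac14w_u\rho A$. Apply it on $[r_0,r]$ with $w_{54}$, and combine it with Lemma \ref{l-cut}, \eqref{e-rho} and $G\ge0$. For
$$
F(r)=\int_{r_0}^r\Big[\tfrac12\big(\tR+\tfrac18(w_{54})_u\big)^2+9.6\,v^2+20|\sigma|^2\Big]A\,dr
$$
we obtain
$$
F\le4Av^2+C_K\big(z^{16}+Az^{1/2}+A^{3/2}\big).
$$
Now $4Av^2\le F'/2.4$. Moreover $A'\le2.05A$, and $2.4/2.05>\frac76$. Integrating this differential inequality from $r$ to $L-1$, where $|v|\le A_T$, gives \eqref{e-cusp}.

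For $A\le z^{15.8}$ the right-hand side of \eqref{e-cusp} is $O(z^{16})$. The range $z^{15.9}\le A\le z^{15.8}$ has length tending to infinity, so it contains a radius $r_1$ as claimed.

Finally, $v'=-\frac14(\tR+6-\rho)-3v-\frac32v^2-\frac12|\sigma|^2$. So, if $|v|\le\delta_0$ on $[r,r+1]$,
\begin{equation}\label{e-v}
|v(r)|\le C(m^{1/2}+m)+C_K\sup_{[r,r+1]}\Theta,\qquad m=\int_r^{r+1}\big[(\tR+6)^2+v^2+|\sigma|^2\big]dr .
\end{equation}
The remaining assertions follow from this and from \eqref{e-cusp}, summed over unit intervals.
\end{proof}

We keep this radius $r_1$ for the rest of the section.

\subsection{The neck and the core}

\begin{prop}\label{p-tame}
The metric $\bar g$ is strictly tame, $G(g)\approx z^{16}$ and $Z(g)\approx z$. The constants do not depend on $K$.
\end{prop}

\begin{proof}
Apply Lemma \ref{l-cut} at $r_1$, and \eqref{e-cal} on $[r,r_1]$ with $w=12u(u^2+1)$. Let $\mathcal P$ denote the bracket in \eqref{e-cal}, computed with $\tR$. The error terms are bounded by the integrals of $C_K\vartheta(\mathcal P+u^4)A$ and $C_Ku^2|\rho|A$. The term containing $\mathcal P$ is absorbed. On the cusp, the others contribute $o(z^{16})$. Below the cusp they contribute at most $Y(r)$, by \eqref{e-rho}, Lemma \ref{l-tame}(i) and the smallness of $\Theta$. Since $G\ge c_0z^{16}$, we get
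\begin{equation}\label{e-master}
G+\int_0^r\tR^2A\,dr+\int_r^{r_1}\mathcal PA\,dr\le4\,A\,w(u)\qquad\text{for all } r\le r_1 .
\end{equation}

\emph{The neck.} Redefine $r_0$ as the largest radius where $|v|=\delta_0/2$, and put $A_0=A(r_0)$. By \eqref{e-cusp} and \eqref{e-v}, $A_0\le C_Kz^{16}$. At $r=r_0$, inequality \eqref{e-master} gives
\begin{equation}\label{e-A0}
G+\int_0^{r_0}\tR^2A\,dr+\int_{r_0}^{r_1}\mathcal PA\,dr\le CA_0 .
\end{equation}
Together with Lemma \ref{l-cusp}, this shows that $\int_{r_0}^L(|\sigma|+|\sigma|^2)dr\le C$. In particular $y(r_0)\approx1$.

By \eqref{e-v}, $\int_{r_0}^{r_0+1}\mathcal PA\,dr\ge cA_0$. So \eqref{e-master} gives $Aw(u)\ge cA_0$ for $r\le r_0$. Let $\tau_0=\tau(r_0)$. It follows that $u\ge c$ for $\tau\le\tau_0$, and $u\ge2$ for $\tau\le\tau_0-C$. In the latter range $\mathcal PA\,dr\ge cY\,d\tau$. So \eqref{e-master} and Gronwall's lemma yield $Y\ge cA_0e^{c(\tau_0-\tau)}$ for all $\tau\le\tau_0$. Hence
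\begin{equation}\label{e-Rhat}
\int_0^{r_0}|\hR|\,d\tau\le\Big(\int_0^{r_0}\tR^2A\,dr\Big)^{1/2}\Big(\int_0^{r_0}\frac{d\tau}Y\Big)^{1/2}+\int_0^{r_0}\frac{|\rho|}u\,dr\le C .
\end{equation}

\emph{The core.} Redefine $r_c$ as the first radius at which $|s-1|$ or $\int_0^r|s-1|^2d\tau$ reaches $\frac12$. We have $r_c<r_0$, by \eqref{e-tau}, because $au$ is very small at $r_0$. On $(0,r_c]$ we have $au\approx1$ and $Y\ge cY(r_c)$.

Write $s=|s|e^{i\theta}$ there. By \eqref{e-Z}, the three functions $|s|^2-1$, $|s|^\cdot$ and $\dot\theta+2|s|\sin\theta$ are bounded by $C|\Ric(\bar g)|/u^2$. Since $\theta\to0$ at the core, this implies
$$
\sup|s-1|^2+\int_0^{r_c}|s-1|^2d\tau\le\frac{C}{Y(r_c)}\int_{r\le r_c}|\Ric(\bar g)|^2dV .
$$
The left-hand side is at least $\frac12$. Using \eqref{e-Q}, \eqref{e-jen} and \eqref{e-A0}, we get
\begin{equation}\label{e-Yc}
Y(r_c)\le C\int_{r\le r_c}|\Ric(\bar g)|^2dV\le C(Z+\eta z),
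\end{equation}
where $\eta$ is as small as we wish.

\emph{Conclusion.} Let $I=\int_{r_c}^{r_0}|3s+5|^2d\tau$. At $r_0$ we have $u\approx1$ and $a\approx A_0^{1/2}$. Integrating \eqref{e-xi} over the neck and using \eqref{e-Rhat} therefore gives
$$
A_0\approx Y(r_c)^{16}e^{-I}.
$$
Thus
$$
c_0(Z+z)^{17}/z\le G\le CA_0\le CY(r_c)^{16}e^{-I}\le C(Z+\eta z)^{16}e^{-I}.
$$
This forces $Z\approx Y(r_c)\approx z$, $G\approx A_0\approx z^{16}$ and $I\le C$. We have now proved (T1)--(T3) with uniform constants. For (T4), use Jensen's inequality and \eqref{e-Q}, together with $Z\le Cz$, \eqref{e-A0} and \eqref{e-cusp}.
\end{proof}

\subsection{The shape}

\begin{prop}\label{p-twist}
Suppose that $\delta-z\le|x(g)-x_0|\le\delta$. Then there is a $K$-admissible metric $g^*$ with $|x(g^*)-x_0|\le\delta/2$ and $\cO(g^*)\ge(1+c\delta^2)\,\cO(g)$.
\end{prop}

\begin{proof}
As $z\to0$, $x(g)$ approaches one of the irrational numbers $x_0\pm\delta$. So in the proof of Lemma \ref{l-thin} we may take $q$ arbitrarily large, and $\Theta\to0$ uniformly on $(0,r_1]$.

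By (T3) there are radii $r'<r''$, with $A(r')\approx z^{19}$ and $A(r'')\approx z^{18}$, at which $|s|\le2$. On $[r'',r_1]$, both $\Theta$ and $\vartheta$ are $O(z^{1/2})$. On the neck $\vartheta^2\le C_K(d/a)^3(Y/z)^{3/5}$, and on the cusp below $r_1$ we have $\vartheta^2\le C_KzA^{1/2}$. So Lemma \ref{l-tame}(iv), \eqref{e-Q} and \eqref{e-A0} give
\begin{equation}\label{e-small}
\int_0^{r_1}(1+|s|^2)\rho^2A\,dr+\int_0^{r'}(1+|s|^2)\tR^2A\,dr=o(z).
\end{equation}
As in \eqref{e-Rhat}, we also have $\int_0^{r''}|\hR|\,d\tau=o(1)$.

\emph{Construction.} We define an invariant metric by going inwards, prescribing $s^*$ and $\hR^*$ as functions of $\tau$.
\begin{enumerate}
\item Leave the exact cusp of $g_0$ along a unit interval, with $v$ and $\sigma$ linear and $\sigma$ real. Arrive at the values $A(r_1)$, $u(r_1)$ and $-|\sigma(r_1)|$.
\item On the $\tau$-interval corresponding to $[r'',r_1]$, take $s^*=-|s|$ and $\hR^*=\tR/u^2$.
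\item Take $s^*=-\frac53$ and $\hR^*=0$ for a time $T^*$. Join $s^*$ linearly to the adjacent values on intervals of length $z$.
\item On the interval corresponding to $(0,r']$, take $s^*=s$ and $\hR^*=0$.
\end{enumerate}
The time $T^*$ is determined by the condition $a^*u^*\to\pi$. It is positive, because $\log au$ drops by an unbounded amount on $[r',r'']$, while the other changes in \eqref{e-tau} are bounded.

\emph{The gain.} On part (2), $u^*/u=1+O(z^{1/2})$, by \eqref{e-rho}. So, by \eqref{e-Z}, its energy is $\int_{r''}^{r_1}(\tR^2+12)A\,dr+o(z^{16})$. Parts (3) and (4) have energy $O(z^{18})$. Using \eqref{e-cal} on part (1) and comparing with Lemma \ref{l-cut}, we obtain
$$
G(g^*)\ge G(g)-o(z^{16}).
$$

\emph{The cost.} Let $\Delta=\int_{r''}^{r_1}(|s|+s_1)\,d\tau$. By Lemma \ref{l-cusp}, $|x(r'')-x(r_1)|\ge\delta/2$. Since $\dot x=2s_2y$ and $s_2^2\le2|s|(|s|+s_1)$,
$$
\frac{\delta^2}4\le8\Delta\int_{r''}^{r_1}y^2|s|\,d\tau\le C\Delta .
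$$
Replacing $s$ by $-|s|$ lowers $\int|3s+5|^2d\tau$ by $30\Delta$.

Integrate \eqref{e-xi} between $r_c$ and $r_1$ for both metrics. At $r_c$ the two values of $\log au$ differ by $o(1)$. At $r_1$ the values of $A$ and $u$ agree, and those of $\log a$ differ by at most $C_KA_T^{1/12}$. Hence
$$
\tfrac8{15}\log\frac{Y^*(r_c)}{Y(r_c)}\le-\Delta+C_KA_T^{1/12}+o(1)\le-c\delta^2 .
$$
So $Y^*\le(1-c\delta^2)Y$ on all of part (4). By \eqref{e-Yc} and \eqref{e-small}, this part contributes at least $cz$ to $\int|\dRic(\bar g)|^2$.

On part (2), replacing $s$ by $-|s|$ does not increase the bracket in \eqref{e-Z}, because it only removes the component of the first term orthogonal to $s$. The changes of $\hR$ on parts (2) and (4) cost $o(z)$, by \eqref{e-small}. Parts (1) and (3) cost $o(z)$, because $Y\le z^5$ there. With \eqref{e-jen}, we conclude that
$$
Z(g^*)\le Z(g)-c\delta^2z .
$$

By construction $g^*$ is invariant on $V$ and $C$-tame, and $x(g^*)=x_0+o(1)$. This proves the proposition.
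\end{proof}

\section{The choice of gauge}\label{s6}

\begin{prop}\label{p-gauge}
If $K$ is large, every efficient $K$-admissible metric $g$ is isometric to a metric $g_2$ whose average is strictly tame and which satisfies
$$
\|h_2\|^2\le K/2,\qquad \|g_2-g_0\|_{H^2(N_0)}=o(1),\qquad |x(g_2)-x(g)|\le z/2 .
$$
Here we assume that $|x(g)-x_0|\le\delta$.
\end{prop}

\begin{proof}
By Proposition \ref{p-tame}, $\bar g$ is strictly tame. So we may construct $\hat g$ in such a way that the constant in \eqref{e-hat} is a number $C_\kappa$ independent of $K$. In this proof, derivatives and norms refer to $\hat g$, and \emph{depth} means $L-r$. Terms containing a positive power of $d/D$ or $\vartheta$ are as small as we wish, in terms of $K$.

\emph{Step 1: the solid torus.} Let $\chi_i(r)$ be cutoff functions subordinate to the slabs, with sum equal to $1$ at depth greater than $\frac72$ and to $0$ at depth less than $3$. Let $\beta(k)=\operatorname{div}k-\frac12d\operatorname{tr}k$.

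On the $i$-th slab, solve $\Delta X_i=\beta(\chi_ih)$ with zero boundary values. The solution has zero average. The energy estimate, Lemma \ref{l-thin} and interior estimates at scale $d$ give
$$
\|\nabla^jX_i\|_{L^2}\le Cd^{3-j}\|\nabla^2h\|_{L^2},\qquad 0\le j\le3,
$$
away from the boundary of the slab. Cut $X_i$ off outside the support of $\chi_i$, and put $k_i=\chi_ih-\mathcal L_{X_i}\hat g$.

All commutators and curvature terms now carry a factor $d/D$. Up to such terms, $\nabla\beta(k_i)=0$. So the linearized Ricci tensor $\Ric'$ satisfies
$$
-\Delta k_i=2\Ric'(k_i)=2\chi_i\Ric'(h).
$$
For compactly supported tensors, integration by parts gives $\|\nabla^2k_i\|_{L^2}\le C\|\Delta k_i\|_{L^2}$. The linearized Bianchi identity bounds $\|\Ric'(k_i)\|_{L^2}$ by the norm of its traceless part. Both bounds hold up to the same small terms.

By \eqref{e-hat}, \eqref{e-sob} and \eqref{e-Q}, the traceless part of $\Ric'(h)$ equals $\dRic(g)-\dRic(\bar g)$, up to $C\kappa|\nabla^2h|$ and small terms. Recall that $Z\le Cz$. Summing with the weight $\omega$, we find that $X=\sum X_i$ satisfies
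$$
\int\omega|\nabla^3X|^2\le CK,\qquad \Big\|\sum\chi_ih-\mathcal L_X\hat g\Big\|\le C+C\kappa\sqrt K .
$$

As in \eqref{e-sob}, $X$ is small in $C^1$. So the maps $\Phi_\lambda=\exp(\lambda X)$, $0\le\lambda\le1$, are diffeomorphisms, equal to the identity on $N_0$. Since $\hat g$ is smooth, $\Phi_\lambda^*\hat g=\hat g+\lambda\mathcal L_X\hat g$ up to a small quadratic term. Let $g^\lambda=(\Phi_\lambda)_*g$. Then
$$
g^\lambda-\hat g=(\Phi_\lambda)_*\big[(\bar g-\hat g)+h-(\Phi^*_\lambda\hat g-\hat g)\big].
$$
Pushing forward multiplies the norm of the second derivatives by at most $C$. It also adds a term $\nabla^3X*(\bar g-\hat g)$, of norm at most $C\kappa\sqrt K$, and small terms.

Since $\hat g$ is invariant, it follows that the non-invariant part of $g^\lambda$ has norm at most $C_\kappa+C\sqrt K$. For $g_1=g^1$ we have the better bound
\begin{equation}\label{e-h1}
\Big(\int_{\mathrm{depth}\ge4}\omega|\nabla^2h_1|^2\Big)^{1/2}\le C_\kappa+C\kappa\sqrt K .
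\end{equation}

The averages of $g$ and $g^\lambda$ are close in $C^0$, and $y\le z^3$ where $A\approx z^{18}$. So $|x(g^\lambda)-x(g)|\le Cz^3$. The path $g^\lambda$ is continuous in $H^2$ and consists of efficient metrics. Apply Proposition \ref{p-tame} with $CK$ in place of $K$. It shows that the set of $\lambda$ for which the average of $g^\lambda$ is strictly tame is open, as well as closed. So $\bar g_1$ is strictly tame.

\emph{Step 2: the thick part.} Consider any sequence of such metrics $g_1$, with $z\to0$. Up to equivariant changes of coordinates, they are bounded in $H^2$ on compact subsets of $N$. We have $\dRic\to0$ in $L^2$. By the Bianchi identity, a subsequence of the scalar curvatures then converges in $L^2_{\rm loc}$ to a constant, and this constant is $-6$ by \eqref{e-cusp}. In harmonic coordinates the metrics therefore converge strongly in $H^2_{\rm loc}$ to a hyperbolic metric on $N$. By (T2), it is complete and has finite volume.

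By Mostow rigidity, there are embeddings $\Psi$ of $M\setminus\{\mathrm{depth}>7\}$ into $N$, homotopic to the inclusion, with $\Psi_*g_1\to g_0$ in $H^2$. The same holds with any fixed depth in place of $7$.

The collar $4\le\mathrm{depth}\le7$ has small injectivity radius, so it is mapped into the cusp of $g_0$. Write $\Psi$ there in horospherical coordinates, and let $\bar\Psi$ be its equivariant average. The second and third derivatives of $\Psi$ are expressed through the Christoffel symbols of $g_1$ and $\Psi_*g_1$. So, by \eqref{e-h1}, the weighted $L^2$ norm of $\nabla^3\Psi$ on the collar is at most $C_\kappa+C\kappa\sqrt K$.

As in \eqref{e-sob}, $\Psi-\bar\Psi$ is small in $C^1$. Hence $\bar\Psi$ is an almost isometric equivariant embedding. It preserves the meridian, so it extends equivariantly over the rest of the solid torus. Interpolating linearly between $\Psi$ and $\bar\Psi$ at depths between $5$ and $6$ gives a diffeomorphism of $M$. Let $g_2$ be the push-forward of $g_1$ by it.

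Then $g_2\to g_0$ in $H^2(N_0)$, and
$$
\|h_2\|\le C_\kappa+C\kappa\sqrt K .
$$
Below the collar, $\bar g_2$ is equivariantly isometric to $\bar g_1$, and above it $\bar g_2$ is close to $g_0$. On the collar, the one-dimensional inequality $\sup|k'|\le C\|k\|_{L^2}^{1/4}\|k\|_{H^2}^{3/4}$ shows that $u$ and $\sigma$ have changed by at most $C_KA_T^{1/8}$. So $g_2$ is $CK$-admissible, and $\bar g_2$ is strictly tame by Proposition \ref{p-tame}.

It remains to choose $\kappa$ with $C\kappa\le\frac14$, and then $K\ge16C_\kappa^2$.
\end{proof}

\section{Proof of Theorem \ref{t-main}}\label{s7}

Fix $K$ as in Proposition \ref{p-gauge}, larger than twice the constant of strict tameness. Then fix the other parameters in the order stated in Section \ref{s2}. For small $z$, let
$$
\mu=\sup\big\{\cO(g):\ g\text{ is $K$-admissible and }|x(g)-x_0|\le\delta\big\}.
$$
By Lemma \ref{l-test} and Proposition \ref{p-tame}, $2c_0/z\le\mu\le C/z$.

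Take a maximizing sequence $g_j$. Its terms are eventually efficient. By Proposition \ref{p-twist}, they eventually satisfy $|x(g_j)-x_0|\le\delta-z$. By Proposition \ref{p-gauge}, after applying diffeomorphisms we may assume that $\bar g_j$ is strictly tame and that
\begin{equation}\label{e-int}
\|h_j\|^2\le K/2,\qquad \|g_j-g_0\|_{H^2(N_0)}\le\delta_1/2,\qquad |x(g_j)-x_0|\le\delta-z/2 .
\end{equation}

Since $z$ is fixed, Lemma \ref{l-tame} bounds $L$, $r_c$ and the length of the core from above and below. By \eqref{e-core}, \eqref{e-hat} and \eqref{e-sob}, after equivariant changes of coordinates in $V\setminus N_0$ the metrics $g_j$ are uniformly equivalent and bounded in $H^2(M)$. Let $g$ be a weak limit.

Strict tameness and \eqref{e-int} pass to the limit, by lower semicontinuity. The functionals $J$ and $Z$ are lower semicontinuous and $G>0$, so $\cO(g)=\mu$.

All the constraints in the definition of $\mu$ hold strictly at $g$, and they depend continuously on the metric in $H^2$. So $g$ is a local maximum of $\cO$ among all $H^2$ metrics on $M$. Differentiating $\log\cO$, we find that $g$ is stationary for $J+\eps Z$, with
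$$
\eps=\frac{17\,G(g)}{Z(g)+z}\approx z^{15}.
$$
By \eqref{e-t} and the regularity recalled in Section \ref{s2}, $g$ is a smooth critical metric of $\mathfrak F^2_t$, with $t=\eps^{-1}-\frac13\approx z^{-15}$. It is not Einstein, because $Z(g)\approx z$. Since every sufficiently small $z$ is allowed, the theorem follows. \qed

\end{document}
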